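# A SHORT PROOF OF THE KHOVANSKI–VARCHENKO THEOREM FOR SINGULAR CYCLES

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Let $H$ be a real Morse polynomial of degree $d+1$, generic at infinity. A theorem of Mourtada bounds, in terms of $d$ alone, the number of limit cycles of a small perturbation of $dH$ of degree $d$ whose Abelian integrals do not vanish identically. We prove it by estimating one holomorphic function of one variable, with no desingularization and no quasi-analytic algebras. The hypothesis on Abelian integrals is not needed.*

## Introduction.

Let $H$ be a real polynomial of degree $d+1\ge2$ in two variables, with top homogeneous part $H_{d+1}$. We assume that

$(*)$ the real critical points of $H$ are nondegenerate, and $H_{d+1}$ has no repeated real linear factor.

Write $\eta_a$ for the 1-form of degree at most $d$ with coefficient vector $a\in\mathbb R^{(d+1)(d+2)}$, and put $\omega_a=dH+\eta_a$.

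**Theorem.** *There is an integer $N(d)$ such that, for every $H$ satisfying $(*)$ and all sufficiently small $a$, the form $\omega_a$ has at most $N(d)$ limit cycles in $\mathbb R^2$, counted with multiplicity.*

This contains the theorem of [M1]. There $(*)$ is required over $\mathbb C$, the perturbation is $\epsilon\eta_v$, and the Abelian integral of $\eta_0$ is assumed not to vanish identically on any annulus of ovals.

We call a number, or a family of functions, **universal** if it can be chosen in terms of $d$ and of the auxiliary numbers already fixed. The constants $C,c>0$, those implicit in $O(\cdot)$, and the meaning of "small" may also depend on $H$.

Suppose that $a_n\to0$ and that each $\omega_{a_n}$ has at least $K$ limit cycles, with multiplicity. We must bound $K$. Select at most $K$ cycles of total multiplicity at least $K$. After passing to a subsequence, their number is constant and each converges in the Poincaré disc.

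If $H_{d+1}$ has a real linear factor, the singular points on the equator are hyperbolic nodes, with eigenvalue ratio $d+1$. Their basins, in forward or backward time, cover the equator, so the cycles stay away from it. Otherwise the equator is a periodic orbit.

A closed orbit meets a transversal segment at most once. Hence a limit containing an oval of $H$, or the equator, is equal to it. Any other limit is a compact part of a critical level. Either it is a centre, or along a subsequence the cycles follow a **circuit**: a cyclic sequence of distinct saddle connections, each starting where the previous one ends. There are at most $d^2$ real critical points, so the number of circuits is universally bounded. The theorem therefore follows from the

**Proposition.** *Along a subsequence, the selected cycles that tend to ovals, centres or the equator have universally bounded total multiplicity. The same holds for those that follow a given circuit.*

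A **loop** will be a closed semialgebraic path of universal complexity in the regular part of a complex level of $H$, together with a transversal line at its base point. In the coordinate $h=H$ on this line, the holonomy of $\omega_a$ is $h+F(h,a)$, where
$$F(h,a)=\sum_{i\ge0} b_i(a)(h-h_*)^i .$$
We use the same notation, with a radial coordinate, at a centre and at a periodic equator. The $b_i$ generate the **Bautin ideal** $\mathcal B\subset\mathbb C\{a\}$. Let $B(a,\rho)$ denote the complex polydisc of centre $a$ and radius $\rho$. The proposition rests on two lemmas.

**Lemma 1.** *There is a universal $L$ such that $b_0,\dots,b_L$ generate $\mathcal B$ and the following holds, with $\beta=\max_{i\le L}|b_i|$. Let $a$ and $\rho$ be small. Let $f$ be holomorphic on $B(a,\rho)$ and lie in $\mathcal B$, meaning that near each point it is a holomorphic combination of $b_0,\dots,b_L$. Then*
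$$|f(a)|\le C\rho^{-L}\beta(a)\sup|f|. \tag{1}$$

**Lemma 2.** *For small $a$, the limit cycles that follow a given circuit closely enough have universally bounded total multiplicity.*

The idea behind Lemma 2 is the following. At distance $t$ from an end of its real domain, $F/\beta$ agrees up to $O(t^M)$ with an elementary function of universal complexity. Its zeros can thus be counted once we know that its size is at least $t^n$ for a universal $n$. We carry this lower bound from a fixed $t$ down to $0$, crossing at most one exceptional scale per corner. The circuit may turn to the side $H>0$ at some corners and to the side $H<0$ at others, so it need not be a limit of ovals.

Khovanski [K] and Varchenko [V] bounded the number of zeros of Abelian integrals. For open annuli on which these integrals vanish, see [GN] and [BN]. Cycles through one or two saddles are treated in [R] and [G]. The proof in [M1] relies on the quasi-regular algebras and the desingularization of derivations developed in [M2]. The preprint [O] states a uniform bound for all polynomial fields, without multiplicities, by a much longer asymptotic analysis. We use none of these results.

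Several ideas are borrowed. Counting zeros by comparison with a finite jet, and raising the order of that jet from one scale to the next, come from [M1] and [M2]. The use of the Bautin ideal and the expansion at a saddle follow [R]. The proof of Lemma 1.1 combines Hörmander's Weierstrass induction [Hö, §7.6] with the induction on analytic zero sets of [T] and [DM2]. For the passage from valency to doubling inequalities, see [FY].

"Definable" refers to the structure $\mathbb R_{\mathrm{an,exp}}$. Besides textbook analytic and semialgebraic geometry, we use three results.

- **(A)** [DM1], [DM2]. A definable set is a finite union of connected analytic cells. In a definable family of sets, the number of connected components is bounded.
- **(B)** [CLR]. If $f(s,\tau)$ is semialgebraic and integrable in $\tau\in\mathbb R^n$ for each $s$, then $\int f(s,\tau)\,d\tau$ is definable.
- **(C)** [C], [Ha, Ch. 2]. If $g$ is holomorphic in the unit disc and takes no value more than $p$ times, then $|g(u)|\le C_p(1-|u|)^{-2p}\max_{i\le p}|g^{(i)}(0)|$.

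## 1. Proof of Lemma 1.

### (a) Division in a definable family.

**Lemma 1.1.** *Let $S$ be a definable analytic cell. For $s\in S$, let $\mathcal M_s\subset\mathbb C\{a_1,\dots,a_m\}^q$ be generated by a sequence $b_0,b_1,\dots$ whose Taylor coefficients are definable real-analytic functions of $s$. There is $L$, independent of $s$, such that:*

*(i) $b_0,\dots,b_L$ generate $\mathcal M_s$;*

*(ii) if $a$ and $\rho$ are small, and $f$ is holomorphic on $B(a,\rho)$, bounded by $1$, and locally a combination of $b_0,\dots,b_L$, then $f(a)=\sum_{i\le L}g_ib_i(a)$ with numbers $|g_i|\le C\rho^{-L}$.*

*Here $C$ and the meaning of "small" depend on $s$.*

**Proof.** Changing the finite set of generators affects only the constants in (ii). We argue by induction on $m$, and then on $\dim S$. We may discard the zeros of any nonzero definable analytic function on $S$, since by (A) they form finitely many cells of smaller dimension.

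We may assume that the $b_i$ are not all zero. Let $\Delta$ be a minor of maximal size, in the matrix with columns $b_i$, that is not identically zero in $(s,a)$. Where $\Delta\ne0$, projection onto the rows of $\Delta$ is injective on the span of the columns. It is therefore enough to treat these rows; at the zeros of $\Delta$, (ii) follows by passing to the limit from nearby centres, with radius $\rho/2$. By Cramer's rule, $\mathcal M_s$ now contains $\Delta\,\mathbb C\{a\}^q$.

Let $e$ be the least order of $\Delta$ at $a=0$, as $s$ varies. If $e=0$, and in particular if $m=0$, then $\Delta$ is a unit outside a set that we discard, and we are done.

Otherwise, in suitable fixed linear coordinates $a=(y,w)\in\mathbb C^{m-1}\times\mathbb C$, the coefficient $\chi(s)$ of $w^e$ in $\Delta$ is not identically zero. Discard its zeros. Then $\Delta$ is a unit times a Weierstrass polynomial $P$ of degree $e$ in $w$. The remainders modulo $P$ of the $w^jb_i$, $j<e$, generate the $\mathbb C\{y\}$-module
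$$\mathcal M'_s=\mathcal M_s/P\,\mathbb C\{a\}^q\subset\mathbb C\{y\}^{qe}.$$
Each of their Taylor coefficients is a polynomial in $1/\chi$ and finitely many of the given coefficients. So the induction hypothesis applies to $\mathcal M'_s$ on each cell of $\{\chi\ne0\}$, with some exponent $L'$. This gives (i).

For (ii), let the centre be $(y_0,w_0)$. Choose a circle about $w_0$, of radius between $\rho/4$ and $\rho/2$, at distance at least $c\rho$ from the roots of $P(y_0,\cdot)$. On it $|P|\ge c\rho^e$, and this persists for $|y-y_0|\le c'\rho^e$. Integrating over this circle, put
$$Q=\frac1{2\pi i}\oint\frac{f(y,\xi)\,d\xi}{P(y,\xi)(\xi-w)},\qquad
R=\frac1{2\pi i}\oint\frac{P(y,\xi)-P(y,w)}{\xi-w}\,\frac{f(y,\xi)}{P(y,\xi)}\,d\xi .$$
Then $R$ is a polynomial of degree less than $e$ in $w$. Its coefficients, and $Q(y_0,w_0)$, are $O(\rho^{-e})$. Moreover $R+PQ$ equals $f$ inside the circle and $0$ outside.

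Thus $R$ is a combination of the $b_i$ near every root of $P(y,\cdot)$. The ring $\mathcal O_y[w]/(P)$ is the product of the local rings of $\{P=0\}$ at these roots. Hence $R$ is, locally in $y$, a combination of the generators of $\mathcal M'_s$. By induction, $R(y_0,\cdot)$ is a combination of their values with coefficients $O(\rho^{-e-eL'})$. These generators, and the vectors generating $P\,\mathbb C\{a\}^q$, are fixed combinations of the $b_i$. Evaluating $f=R+PQ$ at $(y_0,w_0)$ gives (ii). ∎

### (b) The coefficients of the holonomy.

Along a loop $\gamma(\tau)$, choose a continuous semialgebraic family of transversal lines, equal to the given line at both ends. Let $p(\tau,w)$ be the point of the line near $\gamma(\tau)$ at which $H=h_*+w$. The leaves of $\omega_a$ satisfy
$$\frac{dw}{d\tau}=-\frac{\eta_a(\partial_\tau p)}{1+\eta_a(\partial_wp)} .$$
The right side vanishes at $a=0$. By successive approximation, each Taylor coefficient of $F$ in $(w,a)$ is a polynomial in iterated integrals of semialgebraic functions. These are integrals over simplices, so by (B) they are definable in the parameter $s$ of any semialgebraic family of pairs ($H$, loop).

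Finitely many such families contain all our loops. Cut their parameter sets into cells on which $H$, the base point and the transversal are analytic in $s$, and $\gamma$ is continuous in $(s,\tau)$. Nearby loops are then covered by the same chain of flow boxes, so $F$ is analytic in $(s,w,a)$.

At a centre, we translate the singular point of $\omega_a$ to the origin and normalize $H(0)=0$. This replaces $a$ by another small parameter, with $\eta_a(0)=0$. Use the polar angle $\tau$ and $w=|H|^{1/2}$. At a periodic equator, use $w=|H|^{-1/(d+1)}$. In both cases $dw/d\tau$ is analytic at $w=0$ and vanishes at $a=0$. It is also analytic and semialgebraic in $\cos\tau$, $\sin\tau$ and the coefficients of $H$. So the coefficients of $F$ are again definable and analytic.

Lemma 1 now follows from Lemma 1.1 with $q=1$. ∎

### (c) Continuation, and the regular cycles.

Suppose that $F$ continues holomorphically to $U\times B$, where $U\ni h_*$ is a domain and $B$ is a small polydisc near $0$. Let $\Lambda$ be a continuous linear form on the bounded holomorphic functions on an open part of $U$ over which $F$ is bounded. Then
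$$a\mapsto\Lambda F(\cdot,a)\quad\text{lies in }\mathcal B. \tag{2}$$
Indeed, by Krull's intersection theorem, $F$ is a combination of $b_0,\dots,b_L$ near $(h_*,0)$. For $a\in B$, the class of $F(h,\cdot)$ in the finite-dimensional space $\mathcal O_a/(b_0,\dots,b_L,\mathfrak m_a^r)$ is holomorphic in $h$. It vanishes near $h_*$, hence on $U$. So the class of $\Lambda F$ vanishes for every $r$, and Krull's theorem gives (2).

In particular, if $\beta(a)=0$ then $F(\cdot,a)\equiv0$, and there is no limit cycle to count. Otherwise we put $\Phi=F(\cdot,a)/\beta(a)$.

**Lemma 1.2.** *Suppose that $F$ is holomorphic near $U\times\{0\}$. As $a\to0$, the functions $\Phi$ are bounded on each compact subset of $U$. Every limit $\Phi_0$ is a linear combination of the functions $F_\alpha=\partial_a^\alpha F(\cdot,0)$, $|\alpha|\le L$. The largest of its first $L+1$ Taylor coefficients at $h_*$ has modulus $1$.*

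**Proof.** Boundedness follows from (1) and (2) with $\rho$ fixed. If a finite combination $\Lambda$ of point evaluations annihilates these $F_\alpha$, then $\Lambda F=O(|a|^{L+1})$. Taking $\rho=|a|$ in (1) gives $\Lambda\Phi=O(|a|)$, so $\Lambda\Phi_0=0$. The last assertion follows from the definition of $\beta$. ∎

By Hurwitz's theorem, the cycles tending to one oval, one centre or the equator have total multiplicity at most $L$. It remains to bound the number of ovals that are limits.

Every oval meets the horizontal line through some critical point. On such a line there are at most $d$ tangencies with ovals, and the transversal intersections fill a universally bounded number of intervals. Along a subsequence, Lemma 1.2 gives on each interval a nonzero analytic function $\Phi_0$ that vanishes at the limit ovals. By (b), $\Phi_0$ belongs to a universal definable family, so (A) bounds its number of zeros. This proves the first assertion of the proposition. The second is Lemma 2.

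## 2. Proof of Lemma 2.

Consider a circuit in $\{H=0\}$ with $k\le2d^2$ corners. The $j$-th corner lies on the side $\sigma_jH>0$, where $\sigma_j=\pm1$. Let $\Sigma_j$ be a normal line to the connection arriving there, with coordinate $H$. Indices are cyclic.

The separatrices of the perturbed saddle meet $\Sigma_j$ and $\Sigma_{j+1}$ at points $s_j(a)$ and $s'_j(a)$, which are analytic and vanish at $a=0$. Let $D_j$ be the Dulac map, measured from these points. The displacement on $\Sigma_1$ is given by
$$x_1=h-s_1,\qquad x_{j+1}=D_j(x_j,a)+s_j'-s_{j+1},\qquad F=x_{k+1}-x_1. \tag{3}$$

A **quasi-polynomial of size $r$** is a sum of at most $r$ terms $\kappa\, x^\lambda\log^mx$, with $\kappa\in\mathbb C$ arbitrary, $\lambda\in[-r,r]$ and $m\in\{0,\dots,r\}$. On a sector of bounded opening, these form a definable family.

**Lemma 2.0.** *Each $D=D_j$ extends holomorphically to small complex $a$ and small $x$ with $-\pi/2<\arg x<3\pi/2$. On this domain:*

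*(i) $D=x^{1+\mu}\big(\kappa(a)+O(|x|^{1/2})\big)$ and $\partial_xD=x^\mu(1+O(|a|))$, where $\kappa(0)=1$, and $\mu=\mu_j(a)=O(|a|)$ is real for real $a$;*

*(ii) given $i,\alpha,M$, for small real $a$ the function $\partial_x^i\partial_a^\alpha D$ is $O(|x|^{-i})$ and differs by $O(|x|^M)$ from a quasi-polynomial whose size depends only on $i,\alpha,M$.*

**Proof.** We treat $\sigma_j=1$ on the larger sector $|\arg x|<3\pi$. For $\sigma_j=-1$, consider $-D(-x)$.

For every $M$, the foliation has Dulac's normal form
$$\dot X=X,\qquad \dot Y=-Y\big(1+\mu+uQ(u,a)+u^MR(X,Y,a)\big),\qquad u=XY,$$
where $\mu,Q,R$ are holomorphic and vanish at $a=0$. To obtain it, start from Morse coordinates and straighten the separatrices. Then, for $n=0,\dots,M-1$, remove the terms $u^n(\phi(X)+\psi(Y))$ with $\phi(0)=\psi(0)=0$ by substitutions $Y\mapsto Y\exp\big(u^n(\phi_1(X)+\psi_1(Y))\big)$. The divisors are $i-n\mu$ and $i+(i+n)\mu$, with $i\ge1$, and they have modulus at least $i/2$ for small $a$. We rescale so that the chart contains the closed unit bidisc.

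The orbit of $(x,1)$ reaches $X=1$ at the complex time $-\log x$. Along the straight segment of time we have $|Y|\le1$ and $|u|\le|x|^{1/2}$. At time $\tau$, write $u=xe^{-\mu\tau}v$ and $w=x\int_0^\tau e^{-\mu\tau'}d\tau'$. If $R=0$, then
$$\frac{dv}{dw}=-v^2Q\big((x-\mu w)v,a\big),\qquad v(0)=1,$$
so $v$ is a convergent series in $(x,w,a)$. At the final time $w=x\varpi$, where $\varpi=\int_x^1\xi^{\mu-1}d\xi$. By Gronwall's inequality, the term $R$ changes $v$ by $O(|x|^{M/3})$.

The regular transitions from $\Sigma_j$ and to $\Sigma_{j+1}$ multiply their argument by a holomorphic unit $g$. We have $x^{1+\mu}=x-\mu x\varpi$ and $\varpi(gx)=g^\mu\varpi(x)+\varpi(g)$. Therefore
$$D=x^{1+\mu}\big(\Psi_M(x,x\varpi,a)+O(|x|^{M/3})\big)$$
for a convergent series $\Psi_M$. Since $D(x,0)=x$, the bracket is $1+O(|a|)$ by Schwarz's lemma. Truncating $\Psi_M$ and applying Cauchy's inequalities in $x$ and $a$ gives (i) and (ii). ∎

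For a small $t_*$, the function $F$ is thus holomorphic near $U\times\{0\}$, where
$$U=\{0<|h|<2t_*,\ |\arg h-\pi/2|<1/5\}.$$
There it is the displacement along a loop $\gamma_h$, built as follows. Push a compact arc of each connection into the level $H=h$ along its complex normal lines. At each corner, take algebraic Morse coordinates with $H=\sigma_jXY$, obtained by completing the square, in which the corner is the first quadrant. Join the ends of the two arcs by lifting the segment between their $X$-coordinates.

The resulting path from $\Sigma_j$ to $\Sigma_{j+1}$ depends continuously on $h$ for $|\arg\sigma_jh|<3\pi/4$, and it is the real orbit when $\sigma_jh>0$. Its holonomy therefore continues the real transition. The family $(\gamma_h)_{h\in U}$ is semialgebraic of universal complexity. So §1 applies with $h_*=it_*$, and the functions $F_\alpha$ on $U$ belong to a universal definable family.

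Within a small fixed neighbourhood of $0$, the real return map is defined on the interval $(h_-,h_+)$ where all $\sigma_jx_j>0$. We may assume that this interval is not empty. If some $\sigma_j=1$, then $h_-\to0$ as $a\to0$.

**Main Theorem 2.1.** *Suppose that some $\sigma_j=1$. There is $T>0$ such that, for small real $a$ with $\beta(a)\ne0$, the function $F(\cdot,a)$ has a universally bounded number of zeros, with multiplicity, in $(h_-,h_-+\ell]$, where*
$$\ell=\min\{(h_+-h_-)/2,\ T/5\}.$$

### 2.1. Proof of Theorem 2.1.

We take first $T$ and then $a$ small, and $o(1)$ refers to $a\to0$. Put
$$z=h-h_-,\qquad c_j=\lim_{h\downarrow h_-}x_j=o(1),\qquad z_j=x_j-c_j .$$
We regard $F$ and $\Phi$ as functions of $z$. When we vary the parameter near $a$, the numbers $h_-$ and $c_j$ stay fixed.

### (a) A complex domain.

In the plane of $\log z$, consider the path
$$\zeta(t)=\log t+i\min\{\pi/2,\ \log^+(t/\ell)\},\qquad 0<t\le t_* .$$
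It corresponds to $z=it$ for $t\ge T$, and to $z=t$ for $t\le\ell$. For an interval $I$, let $\Omega(I)$ and $\Omega'(I)$ be the sets where $\log z$ is within $1/10$, respectively $1/20$, of $\zeta(I)$. Let $\|f\|_t$ be the supremum of $|f|$ over $|\log z-\zeta(t)|<1/40$.

**Lemma 2.1.1.** *On $\Omega((0,t_*])$ we have*
$$-\pi/3<\arg x_j<4\pi/3,\qquad |x_j|\ge c(|c_j|+|z_j|),\qquad |z_j|=|z|^{1+o(1)}.$$
*For $t\le T$, the function $F$ is holomorphic and $O(1)$ on $\Omega([t,t_*])\times B(a,t^2)$.*

**Proof.** Define $W_1(t)=t$ and $W_{j+1}=W_j\,(|c_j|+W_j)^{\mu_j}$. Then $W_j=t^{1+o(1)}$ and $d\log W_j/d\log t=1+o(1)$. We show by induction on $j$ that, on $\Omega((0,t_*])\cup(0,2\ell)$,
$$z_j=(1+o(1))\,W_j(|z|)\,z/|z| . \tag{4}$$

Assume (4) for $j$. The inequalities of the lemma are clear if $c_j\ge0$. If $c_j<0$, then $x_j<0$ on $(0,2\ell)$, so $W_j(2\ell)\le(1+o(1))|c_j|$. Hence $|z_j|\le\frac45|c_j|$ when $|z|\le\frac32\ell$. At the other points of the domain, $\arg z\ge1/5$. The inequalities follow in both cases, and the segment $(c_j,x_j]$ stays in the sector. By Lemma 2.0(i),
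$$z_{j+1}=z_j\int_0^1\partial_xD_j(c_j+\tau z_j)\,d\tau=(1+o(1))\,z_j\,(|c_j|+|z_j|)^{\mu_j}.$$
Here we used that $\int_0^1|b+\tau b'|^\mu d\tau\to1$ as $\mu\to0$, uniformly for $|b|+|b'|=1$. This proves (4) for $j+1$.

On $\Omega([t,t_*])$ we have $|x_j|\ge ct^{1+o(1)}$, $\partial_xD_j=O(t^{-o(1)})$ and $\partial_aD_j=O(1)$. A change of size $t^2$ in $a$ therefore moves each $x_j$ by $O(t^{2-o(1)})$, which keeps it in the sector of Lemma 2.0. ∎

By (1) and (2), it follows that
$$\Phi=O(|z|^{-2L})\quad\text{on }\Omega((0,T]). \tag{5}$$

### (b) Approximation on windows and necks.

We use two kinds of intervals $I\subset(0,T]$.

- A **window** is an interval $[t^{5/4},t]$. An index $j$ is **inner** if $|c_j|\le t^{1/2}$, and **outer** otherwise. For windows we set $\delta=1/4$.
- For $0<\delta\le1/4$, a **$\delta$-neck** is an interval on which every index is either **inner**, meaning $|c_j|\le t^{1+\delta}$ for all $t\in I$, or **outer**, meaning $t\le|c_j|^{1+\delta}$ for all $t\in I$.

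On a window, a **model** is a holomorphic function from a universal definable family. On a neck, it is a quasi-polynomial in $z$ of universal size. A function is **tame** if it is $O(|z|^{-K})$ for a universal $K$ and, for every $M$, it differs from a model by $O(|z|^M)$.

The family of models may depend on $M$ and $\delta$. The estimates are to be uniform in $a$ and $I$, once $T$ and $a$ are small enough for the given $M$ and $\delta$. Sums and products of tame functions are tame.

**Lemma 2.1.2.** *Every $\partial_a^\alpha F(\cdot,a)$ is tame on $\Omega(I)$.*

**Proof.** The function $x_1$ is tame. By (3) and the chain rule, it suffices to show that if $x_j$ is tame, then so is $f(x_j)$ for every $f=\partial_x^i\partial_a^\alpha D_j(\cdot,a)$. Note that $|x_j|\ge|z|^2$.

If $j$ is outer, then $|z_j/c_j|\le|z|^{\delta/2}$. Apply Taylor's formula to $f$ at $c_j$. Each additional term gains a factor $|z|^{\delta/2}$ in the remainder.

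If $j$ is inner in a window, then $|x_j|\le|z|^{1/3}$. Substitute a sufficiently accurate model of $x_j$ into a sufficiently accurate quasi-polynomial from Lemma 2.0(ii).

It remains to treat an inner index in a neck, where $|c_j/z_j|\le|z|^{\delta/2}$. In a neck, Lemma 2.0(i) shows that, up to a factor $1+O(|z|^{\delta/4})$, the function $z_{i+1}$ is a constant times $z_i^{1+\mu_i}$ for inner $i$, and a constant times $z_i$ for outer $i$. Hence
$$x_j=\xi\,\big(1+O(|z|^{\delta/4})\big),\qquad \xi=\kappa z^\lambda,$$
with $\kappa$ constant and $\lambda=1+o(1)$ real. All derivatives of $f$, evaluated at $\xi$, are tame by Lemma 2.0(ii). Taylor's formula at $\xi$ finishes the proof. ∎

Dividing by $\beta(a)$, however small it is, preserves this property.

**Lemma 2.1.3.** *The function $\Phi$ is tame on $\Omega'(I)$.*

**Proof.** The growth condition is (5). Given $M\ge1$, put $M'=2M+5L$. For each $|\alpha|<M'$, choose a model within $O(|z|^{M'})$ of $\partial_a^\alpha F(\cdot,a)$. Let $V$ be the span of these models.

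Take an interval $I'\subset I\cap[t^2,t]$, with $t\le T$. Let $\Lambda$ be a linear form of norm $1$ on the bounded holomorphic functions on $\Omega(I')$, vanishing on $V$. The function $\Lambda F$ is $O(1)$ on $B(a,t^4)$, and its derivatives of order less than $M'$ at $a$ are $O(t^{M'})$. So it is $O(t^{M'})$ on $B(a,t^5)$. By (1) and (2), $\Lambda\Phi=O(t^{2M})$. The Hahn–Banach theorem gives
$$\operatorname{dist}(\Phi,V)=O(t^{2M})\quad\text{in the supremum norm on }\Omega(I').$$
For a window, take $I'=I$.

For a neck, put $\theta=z\,d/dz$. The space $V$ is annihilated by an operator $E=\prod(\theta-\lambda_i)$ of universal order, with the $\lambda_i$ real and universally bounded. Taking $I'=\{t\}$ and using Cauchy's inequalities, we get $E\Phi=O(|z|^{2M})$ on all of $\Omega'(I)$.

Choose $M_1\in[M,2M]$ at distance at least a universal constant from every $\lambda_i$. If $g=O(|z|^{M_1})$, the equation $(\theta-\lambda_i)\psi=g$ has a solution
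$$\psi=z^{\lambda_i}\int z^{-\lambda_i-1}g\,dz=O(|z|^{M_1}).$$
Here we integrate from the lower end of $I$ if $\lambda_i<M_1$, and from the upper end otherwise. Applying this to each factor, we solve $E\psi=E\Phi$ with $\psi=O(|z|^{M_1})$. Then $\Phi-\psi\in\ker E$ is the required model. ∎

### (c) The lower bound and the count.

Let $G$ be a model on $\Omega'(I)$. By (A), either $G$ is constant or it takes each value at most $p$ times, with $p$ universal. This includes multiplicities, as one sees by moving the value slightly. By (C),
$$\|G\|_t\le C\max_{i\le p}\big|\theta^iG(e^{\zeta(t)})\big|. \tag{6}$$
By Cauchy's inequalities, the right side is at most $C\|G\|_{t'}$ when $|\log(t'/t)|\le1/200$. These constants depend only on $p$. Iteration gives a universal $q\ge1$ such that
$$\|G\|_{t'}\ge c\,(t'/t)^q\,\|G\|_t\qquad(t'\le t\text{ in }I). \tag{7}$$

**Lemma 2.1.4.** *Let $I$ be a neck or a subinterval of a window. If $\|\Phi\|_t\ge t^n$ for all $t\in I$, then $\Phi$ has a universally bounded number of zeros, with multiplicity, in $I\cap(0,\ell]$.*

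**Proof.** Take a model $G$ with $\Phi-G=O(|z|^{n+1})$. By (A), $I\cap(0,\ell]$ splits into a universally bounded number of intervals, on each of which one index $i$ attains the maximum in (6). There
$$|\theta^i\Phi(t)|\ge ct^n-Ct^{n+1}>0 .$$
Since $\Phi$ is real, Rolle's theorem allows at most $i\le p$ zeros on that interval. ∎

The next lemma carries a lower bound a short way, wherever the $|c_j|$ lie.

**Lemma 2.1.5.** *For every $n$ there is a universal $\delta=\delta(n)\in(0,1/4]$ with the following property. Suppose that $t\le T$ and $\|\Phi\|_t\ge t^n$, and put $t_i=t^{(1+\delta)^i}$. Then $\|\Phi\|_{t'}\ge (t')^{n+1}$ for all $t'\in[t_{3k+3},t]$, and this interval lies in a window.*

**Proof.** On the window $[t^{5/4},t]$, take a model with error $O(|z|^{n+2})$. Let $q$ be its exponent in (7), and choose $\delta$ with $(1+\delta)^{3k+3}\le1+1/(4q)$. Then
$$\|\Phi\|_{t'}\ge ct^{n+1/4}-Ct^{n+2}\ge t^{n+1}. \qquad∎$$

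Along a neck, a lower bound travels all the way.

**Lemma 2.1.6.** *Given $n\ge1$ and $0<\delta\le1/4$, put $n'=2+(2L+2n+1)/\delta$. Let $I$ be a $\delta'$-neck containing $r$ and $r'=r^{1+\delta}$. If $\|\Phi\|_{r'}\ge (r')^n$, then $\|\Phi\|_t\ge t^{n'}$ for all $t\le r'$ in $I$.*

The exponent $n'$ does not depend on $\delta'$. Only the required smallness of $T$ and $a$ does.

**Proof.** Take a quasi-polynomial $G$ with $\Phi-G=O(|z|^{n'})$. Choose $\lambda\in[n'-2,n'-1]$ at distance at least a universal constant from its exponents. Write $G=G_-+G_+$, where $G_-$ collects the exponents below $\lambda$ and $G_+$ those above. For $t'\le t$,
$$\|G_\pm\|_t\le C\|G\|_t,\qquad \|G_+\|_{t'}\le C(t'/t)^\lambda\|G_+\|_t,\qquad \|G_-\|_{t'}\ge c(t'/t)^\lambda\|G_-\|_t .$$
These constants do not depend on the coefficients of $G$. Indeed, the jet of $G$ solves a linear system with constant coefficients in $\log z$, and its norm is comparable to $\|G\|_t$. The matrix of this system ranges over a compact set, with spectrum uniformly away from $\lambda$. The functions $G_\pm$ are given by its two spectral projections.

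By (5), $\|G_+\|_{r'}\le Cr^{\delta\lambda-2L}\le Cr^{2n+1}$, which is negligible compared with $(r')^n$. Hence $\|G_-\|_{r'}\ge\frac12(r')^n$. Since $\lambda\ge n$, for $t\le r'$ we obtain
$$\|G\|_t\ge c\,(r')^n(t/r')^\lambda\ge c\,t^\lambda\ge c\,t^{n'-1}.$$
The error $O(t^{n'})$ is negligible compared with this. ∎

We now start the descent. Every limit $\Phi_0$ in Lemma 1.2 belongs to a universal definable family on $U$, and satisfies $\|\Phi_0\|_{t_*}\ge c$. The argument for (7), applied along the imaginary axis, gives $\|\Phi_0\|_T\ge cT^q$. Here $q$ is universal, and $c$ is independent of $T$ and $\Phi_0$. So, for small $T$ and then small $a$,
$$\|\Phi\|_T\ge T^{q+1}.$$

Suppose that we have reached $t\le T$ with $\|\Phi\|_t\ge t^n$. Lemma 2.1.5 gives a lower bound on $[t_{3k+3},t]$. One of the $k+1$ intervals $(t_{3i+3},t_{3i})$, $0\le i\le k$, contains none of the numbers $|c_j|$. Let $\rho$ be the largest $|c_j|$ not exceeding $t_{3i+3}$, or $0$ if there is none. Let $n'$ be given by Lemma 2.1.6 for $n+1$ and $\delta(n)$. Then put
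$$\delta'=\min\{\delta(n),\delta(n')\},\qquad t'=\rho^{1/(1+\delta')} .$$
The interval $[t',t_{3i+1}]\setminus\{0\}$ is a $\delta'$-neck containing $t_{3i+2}$. So Lemma 2.1.6 continues the lower bound, with exponent $n'$, down to $t'$.

If $\rho=0$, we stop. Otherwise we start again from $(t',n')$. Since $\rho\ge(t')^{1+\delta(n')}$, the next value of $\rho$ is strictly smaller. There are therefore at most $k+1$ rounds.

The numbers $n,\delta,n',\delta'$ in these rounds depend only on $d$ and $k$. They can be fixed before $T$ and $a$, which then have only finitely many smallness conditions to satisfy. We have covered $(0,T]$ by at most $2k+2$ intervals to which Lemma 2.1.4 applies. This proves Theorem 2.1. ∎

### 2.2. End of the proof of Lemma 2.

The limit cycles following the circuit are isolated zeros of $F(\cdot,a)$ in $(h_-,h_+)$ near $0$, with the same multiplicities. If $\beta(a)=0$, there are none, by (2) and Lemma 2.1.1. Suppose that $\beta(a)\ne0$.

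If all $\sigma_j=1$, then $\ell=T/5$, and Theorem 2.1 counts all the cycles close to the circuit. If all $\sigma_j=-1$, replace $(H,a)$ by $(-H,-a)$.

If both signs occur, then $h_-$ and $h_+$ both tend to $0$, so $\ell=(h_+-h_-)/2$. Theorem 2.1 counts the zeros in the left half of $(h_-,h_+)$. Applied to $(-H,-a)$, it counts those in the right half. This proves Lemma 2, and with it the proposition and the theorem. ∎

The bound $N(d)$ obtained in this way is not explicit, because the finiteness statements (A) are used without estimates.
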